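# The Kashaev and Chen–Yang volume conjectures beyond a universal threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kashaev's volume conjecture for all two-bridge knots whose continued fraction coefficients exceed an absolute constant, and more generally for all sufficiently twisted arborescent links. These include hyperbolic knots of arbitrarily large volume. We also prove the Chen–Yang conjecture for every Dehn filling of every fundamental shadow link complement along slopes longer than an absolute constant. The same conjecture follows for every manifold with geodesic boundary that has an ideal triangulation whose edge valences exceed that constant.

## 1. Introduction

Let $J_N(K)$ be the $N$-colored Jones polynomial of a link $K$, normalized to be $1$ on the unknot and evaluated at $e^{2\pi i/N}$. For hyperbolic $K$, the volume conjecture of Kashaev [K] and Murakami–Murakami [MM] states that
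$$\lim_{N\to\infty}\frac{2\pi}{N}\log|J_N(K)|=\operatorname{Vol}(S^3\setminus K).$$
For odd $r$, let $TV_r$ be the $SO(3)$ Turaev–Viro invariant at $e^{2\pi i/r}$. Chen and Yang [CY] conjectured that $\frac{2\pi}{r}\log|TV_r(M)|\to\operatorname{Vol}(M)$ for every hyperbolic $M$ that is closed, cusped, or has geodesic boundary.

### Previous results

Kashaev's conjecture has been proved for hyperbolic knots with at most seven crossings (Ekholm for $4_1$; Ohtsuki and Yokota [O1, OY, O2]) and for twist knots with enough twists (Chen–Zhu [CZ]). A preprint of J. Murakami [Mu] treats double twist knots. All these knots have bounded volume. Van der Veen [V] proved it, for odd $N$, for certain octahedral links with many components.

The Chen–Yang conjecture was proved for fundamental shadow link complements $X$ by Belletti–Detcherry–Kalfagianni–Yang [BDKY]. Shen [S], and independently Meng–Wu–Yang–Yang [MWYY], proved it for sufficiently long closed integral fillings of $X$. Their threshold depends on $X$, and their proofs need the total volume loss $\operatorname{Vol}(X)-\operatorname{Vol}(M)$ to be small. Under the same restriction, [MWYY] remarks that rational and partial fillings can be treated. For geodesic boundary, Meng–Wu–Yang [MWY] proved the conjecture for manifolds with a one-edge ideal triangulation.

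### New results

Take a finite rooted tree whose vertex $j$ has degree $\nu_j$ and an integer weight $a_j$. Define a tangle for each vertex recursively. It is the horizontal sum, in any order, of $a_j$ signed horizontal half twists and the tangles of the children of $j$, each rotated by a quarter turn. Joining the left ends of the root tangle to its right ends gives an *arborescent link*. Paths give the two-bridge links with continued fraction $a_1-1/(a_2-\cdots)$. Star-shaped trees give the Montesinos links.

Let $v_8$ be the volume of the regular ideal octahedron. **There is one absolute constant $L$ for which the following three theorems hold.**

**Theorem A.** *Let $K$ be an arborescent link whose tree has $k\ge2$ vertices, with $a_j^2+\nu_j^2\ge L^2$ for all $j$. Then $K$ is hyperbolic, $\operatorname{Vol}(S^3\setminus K)\ge(k-1)v_8$, and for some $c_K>0$,*
$$|J_N(K)|\sim c_K\,N^{3/2}\exp\Big(\frac{N}{2\pi}\operatorname{Vol}(S^3\setminus K)\Big)\qquad(N\to\infty).$$

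This covers every two-bridge knot with at least two coefficients, all satisfying $|a_j|\ge L$, however many there are. It also covers pretzel knots with at least $L$ columns of at least $L$ crossings each. To my knowledge, these are the first hyperbolic knots of unbounded volume for which Kashaev's conjecture is proved.

Color the faces of a regular ideal octahedron alternately black and white. A *block* is its double along the white faces. It has six annular cusps and four boundary thrice-punctured spheres. A *fundamental shadow link complement* [CT] is a connected oriented manifold obtained by gluing blocks along these spheres in pairs. Its cusp tori are tiled by the square vertex links of the octahedra. We measure the length of a slope by giving these squares side $1$.

**Theorem B.** *Let $X$ be any fundamental shadow link complement. Fill any set of its cusps along slopes of length at least $L$, leaving $k'\ge0$ cusps unfilled. The resulting manifold $M$ is hyperbolic, and for some $c_M>0$,*
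$$TV_r(M)\sim c_M\,r^{k'/2}\exp\Big(\frac{r}{2\pi}\operatorname{Vol}(M)\Big)\qquad(r\to\infty,\ r\text{ odd}).$$

The slopes may be rational, and the volume loss may be arbitrarily large.

**Theorem C.** *Let $M$ be a compact orientable $3$-manifold with an ideal triangulation in which every edge has valence at least $L$. Then $M$, which is hyperbolic with geodesic boundary, satisfies the Chen–Yang conjecture. So does every finite cover of $M$.*

**Corollary D.** *The link complements in Theorem A satisfy the Chen–Yang conjecture. If $K$ is a knot and $4(k-1)\ge L$, so does every nontrivial surgery on $K$.*

We do not compute $L$, and we study only the absolute values of the invariants.

### Method

We write each invariant *exactly* as an integral of a product of entire functions, one for each block. We then divide each factor by the exponential of its tangent plane at the geometric point. The critical point equation makes the linear terms cancel in the product, and each quotient has its own Gaussian bound. No error is ever compared with the total volume loss, and this is why $L$ is universal.

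This use of tangent planes is modeled on Casson–Rivin concavity; compare the contour shifts in [BGP]. Theorem A rests on an exact residue formula (Proposition 5). Theorems B and C use Shen's reflection estimate.

**Notation.** We write $|x|$ for the Euclidean norm and $\|x\|$ for the maximum norm. *Even* means even in each variable separately. The symbol $\doteq$ means equality up to a constant factor of modulus one, which may depend on the level. Put $c_8=v_8/2\pi$.

## 2. Uniform geometry of fillings

Label the annuli of a block $1,\dots,6$ so that its boundary spheres meet the triples $123,156,246,345$. Then annuli $1$ and $4$ are opposite.

Let $X$ be a fundamental shadow link complement. Its $j$-th cusp torus is a cycle of $\nu_j$ annuli. Let $\mu_j$ be their core curve. Let $\lambda_j$ be the preferred longitude and $\iota_j$ the mutation integer of [WY]. Write $u_j,v_j$ for the logarithmic holonomies of $\mu_j,\lambda_j$. For $x=(x_j)$, let $x_b\in\mathbb C^6$ be the tuple induced on the annuli of the block $b$.

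**Fact 1** ([C], [WY, Prop. 4.1]; in this normalization, [S, §§2.3, 4.1]). *There is an even holomorphic function near $0\in\mathbb C^6$, real on real points, with*
$$\phi(x)=c_8-\frac\pi2\sum_e x_e^2+O(|x|^4).$$
*For positive $x$, the number $2\pi\phi(x)$ is the volume of the truncated hyperideal tetrahedron with dihedral angles $2\pi x_e$.*

*Put $\Phi(x)=\sum_b\phi(x_b)$ and $u=4\pi ix$. Near the complete structure of $X$, the function*
$$\Psi=4\pi i\,\Phi(x)-2\pi^2\sum_j\iota_jx_j^2$$
*is the Neumann–Zagier potential: $\partial\Psi/\partial u_j=v_j/2$ and $\operatorname{Im}\Psi(0)=\operatorname{Vol}(X)$.*

Let $V$ be the volume of the deformed structure. Fact 1 and the volume formula of [NZ] give, near the complete structure,
$$v_j=2\partial_j\Phi+2\pi i\,\iota_jx_j,\qquad V=\operatorname{Im}\Psi-\frac12\sum_j\operatorname{Re}u_j\operatorname{Im}v_j. \tag{1}$$
In the square tiling, $\mu_j$ is translation by $2$. By (1), $\lambda_j$ is translation by $\iota_j+i\nu_j$. A slope $p_j\mu_j+q_j\lambda_j$ with $q_j\ge1$ is therefore translation by
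$$s_j=q_j(2P_j+i\nu_j),\qquad P_j=\frac{p_j}{q_j}+\frac{\iota_j}{2}.$$

Triangulate the block once and for all by cutting each octahedron into four tetrahedra around a diagonal.

**Lemma 1.** *There is an absolute $\epsilon_1>0$ with the following property. For every $X$, the edge equations have a positively oriented solution with $u=4\pi ix$, depending holomorphically on $x$ for $\|x\|<\epsilon_1$. Each block has volume at least $v_8$, and (1) holds on this whole polydisc.*

*Proof.* The double of a block has six cusps. By [NZ], the holonomies of the six core curves are local coordinates on the solutions of its edge equations near the complete one. Restrict these solutions to one block. On a fixed polydisc we obtain holomorphic positive shapes, of total volume at least $v_8$. They satisfy the equations at the two diagonals and have prescribed holonomies on the six annuli.

Give each block of $X$ the shapes for which every annulus, oriented by $\mu_j$, has holonomy $4\pi ix_j$. The remaining edges lie on the gluing spheres, three on each. For such an edge $e$, let $\alpha_e+\pi i$ and $\alpha'_e+\pi i$ be the sums of the logarithmic shapes on the two sides of the sphere.

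At the puncture shared by edges $e$ and $f$, the two adjacent annuli have holonomies $\pm(\alpha_e+\alpha_f)$ and $\mp(\alpha'_e+\alpha'_f)$. These are equal, so $(\alpha_e+\alpha'_e)+(\alpha_f+\alpha'_f)=0$ for all three pairs $e,f$. Hence $\alpha_e+\alpha'_e=0$, which is the edge equation.

Both sides of each identity in (1) are real analytic, so the identities extend to the polydisc. ∎

Since $\phi$ is even, $\partial_e\phi/x_e$ is holomorphic, and it equals $-\pi$ at $0$. Decrease $\epsilon_1$ so that it stays within $\pi/2$ of $-\pi$. Then
$$\partial_j\Phi=-\pi\nu_jx_j\,(1+\beta_j(x)),\qquad \beta_j\text{ holomorphic},\quad|\beta_j|\le\tfrac12. \tag{2}$$

Let $M$ be obtained by filling the cusps $j=1,\dots,k$, and put
$$S(x)=\Phi(x)+\pi i\sum_{j\le k}\Big(P_jx_j^2-\frac{x_j}{q_j}\Big). \tag{3}$$

**Proposition 2.** *Let $0<\epsilon<\epsilon_1$, and suppose $|s_j|\ge2/\epsilon$ for all $j\le k$. Then $M$ is hyperbolic, with volume at least $v_8$ times the number of blocks. The function $S$ has a critical point $x^*$ with*
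$$\|x^*\|\le\epsilon,\qquad \operatorname{Im}x_j^*<0\ \ (j\le k),\qquad x_j^*=0\ \ (j>k),\qquad 4\pi\operatorname{Re}S(x^*)=\operatorname{Vol}(M).$$

*Proof.* Set $x_j=0$ for $j>k$. By evenness, $\partial_jS=0$ for these $j$. By (2), the remaining equations are
$$x_j=\frac1{q_j\big(2P_j+i\nu_j(1+\beta_j(x))\big)}.$$
The denominator has positive imaginary part and modulus at least $|s_j|/2$. Brouwer's theorem gives a solution with $\|x^*\|\le\epsilon$, and $\operatorname{Im}x^*_j<0$.

By (1), $\partial_jS=(p_ju_j+q_jv_j-2\pi i)/(2q_j)$. So the positively oriented solution of Lemma 1 satisfies Thurston's filling equations on the filled cusps and is complete on the others. Its metric completion is the hyperbolic structure of $M$ [T].

Finally, substitute $\operatorname{Im}v_j=(2\pi-p_j\operatorname{Im}u_j)/q_j$ in (1):
$$\operatorname{Vol}(M)=\operatorname{Im}\Big(\Psi+\sum_{j\le k}\frac{p_ju_j^2-4\pi iu_j}{4q_j}\Big)=\operatorname{Im}\big(4\pi iS(x^*)\big).\qquad∎$$

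## 3. A saddle point estimate proved one block at a time

Let $\varphi$ be either $\phi$, with $d=6$, or its restriction $\phi(x,0,0,x',0,0)$, with $d=2$. Let $\Omega$ be $\mathbb R$ or $[-\frac12,\frac12]$. A sequence of entire functions $F_r$ on $\mathbb C^d$ is a *peak kernel* with phase $\varphi$ if it satisfies two conditions.

* **(K1)** Uniformly near $0$, $F_r=e^{r\varphi}(f+O(1/r))$, where $f$ is holomorphic and $f(0)\ne0$.
* **(K2)** There is $\kappa>0$ such that for every $\theta>0$ there is $\epsilon>0$ with
$$|F_r(x)|\le\exp r\big(c_8+\theta-\kappa|\operatorname{Re}x|^2\big)$$
whenever $\operatorname{Re}x\in\Omega^d$, $\|\operatorname{Im}x\|\le\epsilon$ and $r$ is large.

For small $y\in\mathbb C^d$, define
$$G_{r,y}(x)=F_r(x)\exp\big(-r[\varphi(y)+\nabla\varphi(y)\cdot(x-y)]\big).$$

**Lemma 3.** *There are $\epsilon_0,\gamma,C>0$, depending only on the kernel, with the following properties. Let $\|y\|\le\epsilon_0$, $\operatorname{Re}x\in\Omega^d$, and let $r$ be large. Then*
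$$|G_{r,y}(x)|\le Ce^{-\gamma r|\operatorname{Re}(x-y)|^2}$$
*in each of two cases:*

* *(a) $\operatorname{Im}x=\operatorname{Im}y$;*
* *(b) $\|\operatorname{Im}x\|\le\epsilon_0$ and $|\operatorname{Re}x|\ge\frac12$.*

*Moreover $f(y)\neq0$, the matrix $\operatorname{Re}\varphi''(y)$ is negative definite, and locally uniformly in $w$,*
$$G_{r,y}(y+w/\sqrt r)\to f(y)\,e^{w^T\varphi''(y)w/2}.$$

*Proof.* We have $\varphi''(0)=-\pi I$. Choose $\rho<\frac12$ so that on $|x|\le2\rho$, (K1) holds, $f\ne0$ and $\operatorname{Re}\varphi''\le-2I$. Take $\epsilon_0$ small enough that $|y|\le\rho$. The last assertions then follow from (K1).

Suppose $\operatorname{Im}x=\operatorname{Im}y$ and $|\operatorname{Re}x|\le\rho$. Taylor's formula in the real direction $x-y$ gives $|G_{r,y}(x)|\le Ce^{-r|x-y|^2}$.

In all other cases, $|\operatorname{Re}x|\ge\rho$ and $\|\operatorname{Im}x\|\le\epsilon_0$. Apply (K2) with $\theta=\kappa\rho^2/4$. For small $\epsilon_0$,
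$$|\varphi(y)-c_8+\nabla\varphi(y)\cdot(x-y)|\le C'\epsilon_0(1+|\operatorname{Re}x|)\le\tfrac\kappa4|\operatorname{Re}x|^2.$$
Hence $|G_{r,y}(x)|\le e^{-\kappa r|\operatorname{Re}x|^2/2}\le e^{-\kappa r|\operatorname{Re}(x-y)|^2/8}$. ∎

Now attach a copy of $F_r$ to each block and put
$$E_r(x)=\exp\Big(\pi ir\sum_{j\le k}\big(P_jx_j^2-x_j/q_j\big)\Big)\prod_bF_r(x_b).$$
When $d=2$, the filled cusps will occupy exactly the annuli $1$ and $4$, and we omit the unfilled variables.

Let $x^*$ be given by Proposition 2 with $\epsilon\le\epsilon_0$. Since $\nabla S(x^*)=0$, the linear terms cancel, and we have the exact identity
$$E_r(x)=e^{rS(x^*)}\prod_{j\le k}e^{\pi irP_j(x_j-x_j^*)^2}\prod_bG_{r,x_b^*}(x_b). \tag{4}$$
When $x-x^*$ is real, the middle product has modulus one. Every variable occurs in some block. So for real $w$, with the real parts of the variables in $\Omega$, Lemma 3 gives
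$$\big|e^{-rS(x^*)}E_r(x^*+w/\sqrt r)\big|\le C_Xe^{-\gamma|w|^2},\qquad e^{-rS(x^*)}E_r(x^*+w/\sqrt r)\to c\,e^{w^TS''(x^*)w/2}. \tag{5}$$
The convergence is locally uniform and $c\ne0$. The matrix $\operatorname{Re}S''(x^*)$ is negative definite, so the integral of this Gaussian over any subset of the variables is nonzero.

The constant $C_X$ depends on $X$. The radius $\epsilon_0$ does not.

## 4. Proof of Theorem A

### 4.1 The link complement as a filling

**Lemma 4.** *The complement of an arborescent link $K$ with $k\ge2$ vertices is a filling of a fundamental shadow link complement with the following structure.*

* *There is one filled cusp for each vertex and one block for each edge.*
* *The block of the edge $jj'$ has annuli $1$ and $4$ on the cusps $j$ and $j'$. Its other four annuli lie on the cusps of $K$, and their cores are meridians of $K$.*
* *The filling slopes are $s_j=\pm a_j+i\nu_j$, with the same sign for all $j$.*

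*Proof.* This is a variant of the Agol–Thurston decomposition [La, Appendix]. For each vertex $j$, take a copy of $S^3$ containing the closed $2$-braid with $a_j$ half twists and its axis $C_j$. Remove $\nu_j$ balls, each meeting the braid in two parallel arcs. Gluing the boundary spheres according to the tree, each with a quarter turn, produces $(S^3,K)$.

Between cyclically consecutive balls lies a disc bounded by $C_j$ and punctured twice by $K$. Cut $X=S^3\setminus(K\cup\bigcup_j C_j)$ along all these discs. There is one piece for each edge $jj'$. Its boundary consists of two discs from $j$ and two from $j'$. Four strands of $K$ join each disc from $j$ to each disc from $j'$. An annulus on $C_j$ joins the two discs from $j$, and likewise for $j'$.

After cutting, the half twists can be undone. The piece is then symmetric under reflection in the projection sphere. Each half is a ball bounded by four half discs and four regions of the projection sphere. All eight are ideal triangles, and they are the black and white faces of an octahedron. So the piece is a block, with $C_j$ and $C_{j'}$ on opposite annuli.

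If $a_j=0$, a meridian of $C_j$ lies in the projection sphere. It crosses the $\nu_j$ annuli along sides of squares, so it is translation by $i\nu_j$. Each half twist reglues a disc by a half turn. This shifts the meridian by one square along $\mu_j$, in a direction determined by the handedness of the twist. ∎

Thus $q_j=1$ and $P_j=\pm a_j/2$. Replacing $(P,x)$ by $(-P,-\bar x)$ conjugates $S$ and preserves $\operatorname{Im}x$. So the conclusions of Proposition 2 hold for $P_j=a_j/2$, which we use from now on.

### 4.2 An exact formula

Define entire functions
$$h_l(x)=\prod_{m=0}^{l-1}\frac{\cos\pi\big(\frac{2m+1}{2N}+x\big)\cos\pi\big(\frac{2m+1}{2N}-x\big)}{\sin^2\frac{\pi(m+1)}N},\qquad H_N(x,x')=\sum_{l=0}^{N-1}h_l(x)h_l(x').$$
The kernel $H_N$ is a $q$-Racah sum, of the same shape as Habiro's formula for the Borromean rings. Put also
$$\omega_N(x)=\frac{2\sin2\pi x}{\big(1+(-1)^Ne^{-2\pi iNx}\big)^2}.$$

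**Proposition 5.** *Choose any numbers $\ell_j>0$. Let $\Gamma_j$ be the polygonal path through $-\frac12$, $-\frac12-i\ell_j$, $\frac12-i\ell_j$, $\frac12$. For every arborescent link,*
$$|J_N(K)|=N^{2k}\left|\int_{\Gamma_1\times\dots\times\Gamma_k}\prod_j\omega_N(x_j)\,e^{\pi iN(a_jx_j^2-2x_j)}\prod_{\text{edges }jj'}H_N(x_j,x_{j'})\,dx\right|. \tag{6}$$

*Proof.* Put $n=N-1$. We use the Kauffman bracket at $A=e^{\pi i/2R}$, with $R>N$ irrational, and then let $R\to N$. Write $\{m\}=2\sin(\pi m/R)$ and $[m]=\{m\}/\{1\}$. The standard skein formulas used below are in [KL].

The skein space of a ball with four boundary points colored $n$ is an algebra under horizontal sum. It has a basis of orthogonal idempotents $e_0,\dots,e_n$, where $e_m$ factors through the color $2m$. We identify it with the algebra of functions on the distinct nodes
$$z_m=2\cos2\pi\xi_m,\qquad \xi_m=\frac{2m+1}{2R}-\frac12\qquad(0\le m\le n).$$

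*Crossings.* A horizontal half twist acts on $e_m$ by $(-1)^{n-m}A^{\pm(2m(m+1)-n(n+2))}$. Up to a unimodular factor independent of $m$, this is $e^{\pm\pi iR\xi_m^2}$. Mirroring does not change $|J_N|$, so we take the plus sign for a positive half twist. The function $e^{\pi iRx^2}$ on $|\operatorname{Re}x|<\frac12$ is even. It is therefore a holomorphic function of $z=2\cos2\pi x\in\mathbb C\setminus(-\infty,-2]$.

*Quarter turns.* Let $B_l$ be the crossingless diagram with $l$ turnbacks on the left, $l$ on the right, and $n-l$ horizontal strands at both top and bottom. A quarter turn sends $B_l$ to $B_{n-l}$.

The diagram $B_l$ kills $e_m$ if $m>n-l$. Otherwise, capping $l$ strands of the vertex $(n,n,2m)$ gives a multiple of the vertex $(n-l,n-l,2m)$, and adding $l$ cups to the latter gives back the former. Closing up shows that the multiple is $\Theta(n,n,2m)/\Theta(n-l,n-l,2m)$, where the theta net is
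$$\Theta(n,n,2m)=(-1)^{n+m}\frac{[n+m+1]!\,[n-m]!\,[m]!^2}{[n]!^2\,[2m]!}.$$
Now $\{n-s+m+1\}\{n-s-m\}=z_{n-s}-z_m$. So in both cases $B_l$ is represented by the polynomial
$$\frac1{d_l}\prod_{s=0}^{l-1}(z-z_{n-s}),\qquad d_l=\prod_{s=0}^{l-1}\{n-s\}^2.$$

Thus the $B_l$ form a Newton interpolation basis. A holomorphic function $t(z)$ represents $\sum_ld_l\,t[z_{n-l},\dots,z_n]\,B_l$, where brackets denote divided differences. Put $\chi(z)=\prod_{m=0}^n(z-z_m)$. Replace $l$ by $n-l$ and write the divided differences as Cauchy integrals around the nodes. The quarter turn of $t$ is then represented by
$$t^\circ(z)=\frac1{2\pi i}\oint\ \sum_{l=0}^n\frac{d_{n-l}}{d_l}\prod_{s=0}^{l-1}(z-z_{n-s})(z'-z_s)\ \frac{t(z')\,dz'}{\chi(z')}. \tag{7}$$

*Closure.* Closing $t$ is the same as capping $t^\circ$ on the left and on the right. After division by the value of the unknot, this gives $t^\circ(z_0)$.

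*The limit.* Iterating (7) over the tree expresses the normalized invariant as a $k$-fold integral. It is continuous at $R=N$, because the contours stay away from the colliding nodes.

At $R=N$ we have $z_{n-s}=z_s$ and $d_l=\{l\}!^2$. Also $d_ld_{n-l}=N^2$, since $\prod_{m=1}^{N-1}\{m\}=N$. So the sum in (7) becomes $N^2H_N(x,x')$. At $z=z_0$ only the term $l=0$ survives, and the sum is $N^2$. Finally,
$$\chi=2\cos2\pi Nx+2(-1)^N=e^{2\pi iNx}\big(1+(-1)^Ne^{-2\pi iNx}\big)^2,\qquad dz=-4\pi\sin2\pi x\,dx.$$
The $j$-th contour can be deformed to the image of $\Gamma_j$, which goes once around the nodes and runs along the two sides of the slit near $-2$. This gives (6). ∎

As a check, take $N=2$ and two vertices. The residues give $|a_1a_2-1|$, the determinant of the link.

### 4.3 The kernel

**Lemma 6.** *With $r=2N$, the functions $F_r=N^{3/2}H_N$ form a peak kernel on $\Omega=[-\frac12,\frac12]$ with phase $\phi(x,0,0,x',0,0)$.*

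*Proof.* For $0\le t\le1$ and real $x$ with $|x|\le\frac12$, put
$$g(t,x)=\int_0^t\log\left|\frac{\cos\pi(\tau+x)\cos\pi(\tau-x)}{\sin^2\pi\tau}\right|d\tau,\qquad\text{so that}\qquad \partial_xg=\log\left|\frac{\cos\pi(t+x)}{\cos\pi(t-x)}\right|.$$

*Step 1: the maximum of $g$.* The sign of $\partial_xg$ is that of $-\sin2\pi t\,\sin2\pi x$. For $t\ge\frac12$ this gives $g(t,x)\le g(t,\frac12)=0$. For $0<t<\frac12$, the function $g$ is strictly decreasing in $|x|$. In that range, $g(t,0)=\int_0^t\log\cot^2\pi\tau\,d\tau$ has its unique maximum at $t=\frac14$, with value $c_8$. The Hessian of $g$ at $(\frac14,0)$ is $\operatorname{diag}(-4\pi,-2\pi)$. By compactness, for some $\kappa>0$,
$$g(t,x)\le c_8-2\kappa\big(x^2+(t-\tfrac14)^2\big). \tag{8}$$

*Step 2: (K2).* For each $\theta>0$ there is $\epsilon>0$ such that, for large $N$ and all $l$,
$$|h_l(x)|\le\exp N\big(g(l/N,\operatorname{Re}x)+\theta\big)\qquad(|\operatorname{Im}x|\le\epsilon). \tag{9}$$
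Indeed, $|\cos(\alpha+i\beta)|^2=\cos^2\alpha+\sinh^2\beta$. So the logarithm of the numerator of $|h_l|$ is bounded by Riemann sums of the smooth function $\frac12\log(\cos^2+\sinh^2\pi\epsilon)$. This function tends to $\log|\cos|$ in $L^1$ as $\epsilon\to0$. The logarithm of the denominator is $N\int_0^{l/N}\log\sin^2\pi\tau\,d\tau+O(\log N)$. This proves (9). Together, (8) and (9) give (K2).

*Step 3: (K1).* We use the standard double sine interpolation of quantum factorials (see [S, §A.1]). It gives a zero-free holomorphic function $Y_N$ on $0<\operatorname{Re}t<1$ with
$$\frac{Y_N(t+\frac1{2N})}{Y_N(t-\frac1{2N})}=2\sin\pi t,\qquad \prod_{m=1}^l2\sin\frac{\pi m}N=\sqrt N\,Y_N\Big(\frac{2l+1}{2N}\Big).$$
On compact sets, $\log Y_N(t)=N\int_0^t\log(2\sin\pi\tau)\,d\tau+O(1/N)$.

Continue $g$ holomorphically near $(\frac14,0)$. There $h_l(x)=\tilde h(l/N,x)$, where
$$\tilde h(t,x)=\frac{Y_N(\frac12+x+t)}{N\,Y_N(\frac12+x-t)\,Y_N(t+\frac1{2N})^2}=\frac{e^{Ng(t,x)}}{2N\sin\pi t}\big(1+O(1/N)\big).$$

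Put $Q(t)=\tilde h(t,x)\tilde h(t,x')$. Fix a small $\rho>0$, and choose $t_\pm\in\frac1N(\mathbb Z+\frac12)$ within $1/N$ of $\frac14\pm\rho$. Let $C_\pm$ run from $t_-$ to $t_+$ along the upper and lower halves of a thin rectangle of fixed height. The residue theorem gives
$$\sum_{t_-<l/N<t_+}Q(l/N)-N\int_{t_-}^{t_+}Q\,dt=N\sum_\pm\int_{C_\pm}\frac{Q(t)\,dt}{e^{\mp2\pi iNt}-1}.$$
On $C_\pm$, the reciprocal of the denominator is $O(e^{-2\pi N|\operatorname{Im}t|})$. If the rectangle is thin enough, then on $C_\pm$ the quantity $2\operatorname{Re}g(t,0)-2\pi|\operatorname{Im}t|$ is below $2c_8$ by a fixed amount. This gap persists for small $x,x'$. The terms of $H_N$ outside $(t_-,t_+)$ are controlled by (8) and (9).

So for some $\eta>0$ and all small $x,x'$,
$$H_N=N\int_{t_-}^{t_+}Q\,dt+O(e^{N(2c_8-\eta)}).$$
The function $g(t,x)+g(t,x')$ has a nondegenerate critical point $t_*$ near $\frac14$. Call its critical value $2\varphi(x,x')$; thus $\varphi(0,0)=c_8$. Move the integral to the horizontal line through $t_*$, along which the real part of this function is strictly concave. For small $x,x'$, the connecting segments and the error above are exponentially negligible. Laplace's method gives (K1) with phase $\varphi$.

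*Step 4: the phase.* The critical equation is
$$(\cos^2\pi x-\sin^2\pi t_*)(\cos^2\pi x'-\sin^2\pi t_*)=\sin^4\pi t_*,$$
that is, $\cot^2\pi t_*=\tan^2\pi x+\sec^2\pi x'$. Hence
$$\partial_x\varphi=\tfrac12\partial_xg(t_*,x)=-\operatorname{artanh}(\tan\pi t_*\tan\pi x)=-\operatorname{arsinh}(\tan\pi x\cos\pi x').$$

By Schläfli's formula, $\partial_1\phi=-\ell/2$, where $\ell$ is the length of edge $1$ of the truncated tetrahedron. Let the angles tend to $(2\pi x,0,0,2\pi x',0,0)$ with $x,x'>0$, and put $c=\cos2\pi x$, $c'=\cos2\pi x'$. The cofactor formula for edge lengths in terms of the Gram matrix gives
$$\cosh\ell=\frac{2+2c+c'(1-c^2)}{(1+c)^2},\qquad\text{that is,}\qquad\sinh\frac\ell2=\tan\pi x\cos\pi x'.$$
So $\varphi$ and $\phi(x,0,0,x',0,0)$ have the same $x$-derivative. By symmetry they have the same $x'$-derivative, and both equal $c_8$ at $0$. ∎

### 4.4 Conclusion

Take $\epsilon_0$ and $\gamma$ from Lemma 3 for this kernel. Fix $\epsilon<\min(\epsilon_0,\epsilon_1,\frac14,\gamma/200)$, and require $L\ge2/\epsilon$. All these constants are absolute. Lemma 4 and Proposition 2 give hyperbolicity, the volume bound and the point $x^*$.

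Take $\ell_j=-\operatorname{Im}x_j^*$ in (6). With $r=2N$,
$$|J_N(K)|=N^{(k+3)/2}\Big|\int_{\Gamma_1\times\dots\times\Gamma_k}E_r(x)\prod_j\omega_N(x_j)\,dx\Big|.$$
On the horizontal part of $\Gamma_j$, $\omega_N\to2\sin2\pi x$ uniformly. On the vertical parts, $(-1)^Ne^{-2\pi iNx}>0$, so $\omega_N$ is bounded.

First let all variables lie on the horizontal parts. By (5) and dominated convergence, this contributes $(c+o(1))\,r^{-k/2}e^{rS(x^*)}$ to the integral. Here $c\neq0$, because $\sin2\pi x_j^*\ne0$.

Now let the variables in a nonempty set $I$ lie on vertical parts, and the others on horizontal parts. The real part of the equation $\partial_jS(x^*)=0$, together with (2), gives $|P_j\operatorname{Im}x_j^*|\le\nu_j\epsilon$. So for $j\in I$,
$$\big|e^{\pi irP_j(x_j-x_j^*)^2}\big|\le e^{2\pi r\nu_j\epsilon}.$$
Also $|\operatorname{Re}(x_j-x_j^*)|\ge\frac14$ for $j\in I$. By Lemma 3, an edge with $m$ endpoints in $I$ has $|G_{r,x_b^*}(x_b)|\le Ce^{-\gamma rm/16}$. By (4),
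$$|e^{-rS(x^*)}E_r(x)|\le C^{k-1}\exp\Big(-r\big(\tfrac\gamma{16}-2\pi\epsilon\big)\sum_{j\in I}\nu_j\Big),$$
which is exponentially small.

Therefore $|J_N(K)|\sim c_KN^{3/2}e^{2N\operatorname{Re}S(x^*)}$. Since $4\pi\operatorname{Re}S(x^*)=\operatorname{Vol}(S^3\setminus K)$, Theorem A follows. ∎

## 5. Proof of Theorem B

Now $r$ is odd, and $a$ denotes a color in $I_r=\{0,2,\dots,r-3\}$ or a tuple of colors. Put
$$D_r=\frac{\sqrt r}{2\sin(2\pi/r)},\qquad x(a)=\frac{a+1}r-\frac12,\qquad\mathcal L=\frac1r\Big(\mathbb Z+\frac12\Big).$$
The points $\pm x(a)$, for $a\in I_r$, list $\mathcal L\cap(-\frac12,\frac12)$ without repetition. Let $\tau_r$ be the quantum $6j$-symbol in the convention of [WY] and [S, §1.3.5], extended by zero to inadmissible tuples.

**Fact 2** ([WY, Prop. 2.6]). *The Reshetikhin–Turaev vector of $X$, in the basis given by $(\mu_j,\lambda_j)$, has coordinates*
$$Z_r(X;a)=D_r^{\#\text{blocks}}\prod_j(-1)^{\iota_ja_j/2}e^{\pi i\iota_ja_j(a_j+2)/2r}\prod_b\tau_r(a_b).$$

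**Fact 3.**

(a) ([S, Theorem 2.2, (A.31), (B.5.2), (B.6.1)], averaged over sign changes.) *There are $\delta,\eta>0$ and even holomorphic functions $\mathcal B_r=e^{r\phi}(b_0+O(1/r))$ on $\|x\|<\delta$, with $b_0$ holomorphic and $b_0(0)\ne0$, such that*
$$D_r|\tau_r(a)|=\mathcal B_r(x(a))+O(e^{r(c_8-\eta)})\qquad\text{for }\|x(a)\|<\delta.$$

(b) ([BDKY], [PW]; see [S, §2.3].) *For each $\rho>0$ there is $\eta>0$ such that $D_r|\tau_r(a)|=O(e^{r(c_8-\eta)})$ whenever $\|x(a)\|\ge\rho$.*

### 5.1 An exact even interpolation of the $6j$-symbol

We first remove the signs. For each of the four triples $f$, let $T_f$ be half its color sum. Define $\varepsilon_f\in\{0,1\}$ by $\varepsilon_f\equiv T_f+\frac{r-3}2\pmod 2$, and set
$$\tilde\tau_r=(-1)^{(r-3)/2}\,\tau_r\prod_fi^{\,T_f-\varepsilon_f}.$$
By definition, $\tau_r$ is the product of $i^{-\sum_fT_f}$, four triangle factors and a Racah sum. For small $x(a)$, the triangle factors have phases $i^{\varepsilon_f}$, and all Racah terms have sign $(-1)^{(r-3)/2}$ [S, §2.2]. So $\tilde\tau_r=|\tau_r|$ there.

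In the product over blocks, each gluing sphere contributes $i^{2(T_f-\varepsilon_f)}=(-1)^{(r-3)/2}$, which does not depend on the colors. Also $(-1)^{\iota a/2}e^{\pi i\iota a(a+2)/2r}\doteq e^{\pi ir\iota x(a)^2/2}$ for $a\in I_r$. Thus, for all colorings,
$$Z_r(X;a)\doteq\prod_je^{\pi ir\iota_jx(a_j)^2/2}\prod_bD_r\tilde\tau_r(a_b). \tag{10}$$

Let $W_r$ be the even function on $\mathcal L^6$, supported in $(-\frac12,\frac12)^6$, with $W_r(x(a))=D_r\tilde\tau_r(a)$. A related extension to reflected colors appears in [MWYY]. We interpolate $W_r$ by a sampling series with a Gaussian multiplier, a standard device in sampling theory:
$$F_r(x)=\sum_{\xi\in\mathcal L^6}W_r(\xi)\prod_{e=1}^6\sigma(x_e-\xi_e),\qquad\sigma(t)=\frac{\sin\pi rt}{\pi rt}\,e^{-rt^2}.$$
Then $F_r$ is entire and even, it has Gaussian decay in horizontal strips, and it equals $W_r$ exactly on $\mathcal L^6$.

**Lemma 7.** *The functions $F_r$ form a peak kernel on $\Omega=\mathbb R$ with phase $\phi$.*

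*Proof.* By Fact 3, $|W_r(\xi)|\le Ce^{r(c_8-2\kappa|\xi|^2)}$ for some $0<\kappa\le\frac12$. For $|\operatorname{Im}t|\le\epsilon\le\frac12$ we have $|\sigma(t)|\le e^{r(4\epsilon-(\operatorname{Re}t)^2)}$. Since $|\xi|^2+|y-\xi|^2\ge\frac12|y|^2$ for real $y$,
$$|F_r(x)|\le Cr^6\exp r\big(c_8+24\epsilon-\kappa|\operatorname{Re}x|^2\big)\qquad(\|\operatorname{Im}x\|\le\epsilon).$$
This is (K2).

For (K1), decrease $\delta$ so that $\operatorname{Re}\phi(z)\le c_8+C_0|\operatorname{Im}z|^2$ on $\|z\|<\delta$. Choose $\rho\in[\delta/4,\delta/2]$ with $r\rho\in\mathbb Z$, and put $s=\min(\delta/2,\,2/(C_0+1))$. Let $\mathcal R$ be the rectangle $|\operatorname{Re}z|\le\rho$, $|\operatorname{Im}z|\le s$. Let $\|x\|\le\delta'$, with $\delta'$ small. Call an error *negligible* if it is $O(e^{r(c_8-\eta'+C'\delta')})$, with $\eta',C'>0$ independent of $\delta'$.

In the sum defining $F_r$, discard the points with $\|\xi\|>\rho$, and replace $W_r$ by $\mathcal B_r$ at the others. The error is negligible. Here we use that $\mathcal B_r$ is even, so that Fact 3(a) holds at the reflected lattice points too.

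For $\psi$ holomorphic on $\mathcal R$ and $y$ inside $\mathcal R$, the residue theorem gives
$$\sum_{\xi\in\mathcal L,\,|\xi|<\rho}\psi(\xi)\sigma(y-\xi)=\psi(y)-\frac1{2\pi i}\oint_{\partial\mathcal R}\frac{\cos\pi ry}{\cos\pi rz}\,\frac{e^{-r(y-z)^2}\psi(z)}{z-y}\,dz.$$
Apply this in all six variables. We obtain $\mathcal B_r(x)$ plus terms in which a nonempty set of variables is integrated over $\partial\mathcal R$.

On $\partial\mathcal R$ we have $|\cos\pi rz|\ge\frac14e^{\pi r|\operatorname{Im}z|}$ for large $r$. Up to $O(\delta')$, each integrated variable therefore adds to the exponential rate $c_8$ at most
$$-\pi|\operatorname{Im}z|+(C_0+1)(\operatorname{Im}z)^2-(\operatorname{Re}z)^2\le-\min(s,\rho^2).$$
So $F_r-\mathcal B_r$ is negligible. For small $\delta'$ it is exponentially smaller than $|e^{r\phi(x)}|$, which proves (K1). ∎

### 5.2 The filling solid torus

On $\mathbb C^{I_r}$, define symmetric matrices
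$$\mathbf S_{aa'}=\frac2{\sqrt r}\sin\frac{2\pi(a+1)(a'+1)}r,\qquad\mathbf T=\operatorname{diag}\big(e^{\pi ia(a+2)/r}\big).$$
Write $p/q=b_1-1/(b_2-\cdots-1/b_m)$ with $b_2,\dots,b_m\ge2$. Rational surgery is integral surgery on a chain with these framings. So filling along $p\mu+q\lambda$ applies, up to a phase, the functional
$$\mathcal K(\mathbf y)=\big(\mathbf S\mathbf T^{b_m}\cdots\mathbf S\mathbf T^{b_1}\mathbf y\big)_0.$$
For an even Schwartz function $\psi$, define $\Pi\psi\in\mathbb C^{I_r}$ by $(\Pi\psi)_a=\sum_{l\in\mathbb Z}(-1)^l\psi(x(a)+l)$.

**Lemma 8.** *There are a real number $p'$, independent of $r$, and unimodular numbers $\zeta_{n,r}$ such that, for every even Schwartz function $\psi$,*
$$\mathcal K(\Pi\psi)=2\sqrt{\frac rq}\sum_{n=1,3,5,\dots}\zeta_{n,r}\int_{\mathbb R}\sin\frac{\pi(2x-np')}q\;e^{\pi ir(px^2-nx)/q}\,\psi(x)\,dx.$$

*Proof.* Put $\hat T\psi=e^{\pi irx^2}\psi$ and $\hat S\psi(x)=\sqrt r\int e^{-2\pi irxy}\psi(y)\,dy$.

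On $\mathcal L$, the function $e^{\pi irx^2}$ has period $1$, and $e^{\pi irx(a)^2}\doteq\mathbf T_{aa}$. So $\Pi\hat T\doteq\mathbf T\Pi$.

By Poisson summation and evenness,
$$(\Pi\hat S\psi)_a=\frac1{\sqrt r}\sum_{y\in\mathcal L}\cos\big(2\pi r\,x(a)y\big)\psi(y)=\frac2{\sqrt r}\sum_{a'}\cos\big(2\pi r\,x(a)x(a')\big)(\Pi\psi)_{a'}.$$
The second equality holds because the cosine changes sign under $y\mapsto y+1$ and vanishes on $\frac12+\mathbb Z$. The last cosine equals $-\sin\frac{\pi r}2\,\sin\frac{2\pi(a+1)(a'+1)}r$. So $\Pi\hat S\doteq\mathbf S\Pi$.

Hence $\mathcal K(\Pi\psi)\doteq(\Pi U\psi)_0$, where $U=\hat S\hat T^{b_m}\cdots\hat S\hat T^{b_1}$. Induction on $m$, using the Fresnel integral, gives a real $p'$ with
$$U\psi(w)\doteq\sqrt{r/q}\int e^{\pi ir(px^2-2xw+p'w^2)/q}\,\psi(x)\,dx.$$
Since $x(0)=\frac1r-\frac12$ and $U\psi$ is even,
$$(\Pi U\psi)_0=\sum_{n=1,3,5,\dots}(-1)^{(n+1)/2}\Big[U\psi\big(\tfrac n2+\tfrac1r\big)-U\psi\big(\tfrac n2-\tfrac1r\big)\Big].$$
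Substituting the integral for $U\psi$ proves the lemma. ∎

### 5.3 Conclusion

Take $\epsilon_0$ from Lemma 3 for the kernel of Lemma 7. Fix $\epsilon<\min(\epsilon_0,\epsilon_1,\frac14)$ and require $L\ge2/\epsilon$. The slope $\mu_j$ has length $2<L$, so every filling slope can be written with $q_j\ge1$. Let $x^*$ be given by Proposition 2.

Fix colors $a'$ on the unfilled cusps and set $x_j=x(a'_j)$ for $j>k$. In the filled variables, consider the even Schwartz function
$$\psi=\prod_{j\le k}e^{\pi ir\iota_jx_j^2/2}\prod_bF_r(x_b).$$
It vanishes at the lattice points outside $(-\frac12,\frac12)^k$. By (10), applying $\Pi$ in each variable gives the vector $Z_r(X;\cdot,a')$ up to a phase. Lemma 8 then gives the exact formula
$$|Z_r(M;a')|=\frac{2^kr^{k/2}}{\sqrt{q_1\cdots q_k}}\left|\sum_{n}\zeta_{n,r}\int_{\mathbb R^k}E_r(x)\prod_{j\le k}\sin\frac{\pi(2x_j-n_jp_j')}{q_j}\;e^{-\pi ir(n_j-1)x_j/q_j}\,dx_j\right|.$$
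Here $n$ runs over $k$-tuples of positive odd integers, and $|\zeta_{n,r}|=1$.

Shift each contour to $\operatorname{Im}x_j=\operatorname{Im}x_j^*<0$. This is allowed because $F_r$ is entire with Gaussian decay. On the new contour the sines are bounded independently of $n$ and $r$. The last exponential has modulus $e^{-\pi r(n_j-1)|\operatorname{Im}x_j^*|/q_j}$. Summed over all $n\ne(1,\dots,1)$, the products of these factors tend to zero. For $n=(1,\dots,1)$, the sines do not vanish at $x^*$, because $x^*_j$ is not real.

Substitute $x=x^*+w/\sqrt r$, and let $w'=\sqrt r\,x(a')$ be the unfilled part of $w$. By (5),
$$e^{-r\operatorname{Re}S(x^*)}|Z_r(M;a')|\le Ce^{-\gamma|w'|^2}.$$
By dominated convergence, the left side equals a fixed positive Gaussian function of $w'$ plus $o(1)$, locally uniformly in $w'$. When $k'=0$, this function is a positive constant.

Finally, $TV_r(M)=\sum_{a'}|Z_r(M;a')|^2$ ([BP], [DKY]). This is a Riemann sum of mesh $2/\sqrt r$ in $k'$ variables. Therefore $TV_r(M)\sim c_M\,r^{k'/2}e^{2r\operatorname{Re}S(x^*)}$, and Proposition 2 gives Theorem B. ∎

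## 6. Proofs of Theorem C and Corollary D

*Theorem C.* We may assume $L\ge7$, so that $M$ is hyperbolic with geodesic boundary [CFMP]. Remove neighborhoods of the edges of the triangulation. Each truncated tetrahedron becomes an octahedron. Color its truncation faces white and its other faces black.

Doubling along the white faces gives a fundamental shadow link complement $X$. It has one block for each tetrahedron and one cusp for each edge, and $\nu_j$ is the valence of that edge. The double $DM$ is the filling of $X$ along the meridians of the edges. Such a meridian runs along the white sides of $\nu_j$ squares, so it has length $\nu_j\ge L$.

By Theorem B,
$$|Z_r(DM)|=TV_r(DM)^{1/2}\sim c\,e^{r\operatorname{Vol}(DM)/4\pi}=c\,e^{r\operatorname{Vol}(M)/2\pi}.$$
By the doubling formula ([BP], [DKY, Theorem 3.1]), $|TV_r(M)|$ equals $|Z_r(DM)|$ times a fixed power of $D_r$. Since $D_r$ grows polynomially, the conjecture holds for $M$. A finite cover carries the lifted triangulation, which has the same valences. ∎

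*Corollary D.* The first claim follows from Lemma 4 and Theorem B. If $K$ is a knot, its cusp in $X$ consists of $4(k-1)$ annuli whose cores are meridians. So every other slope on it has length at least $4(k-1)$, and Theorem B applies again. ∎
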